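\documentclass{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ca}{\mathsf C}
\newcommand{\eps}{\varepsilon}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\im}{\operatorname{im}}
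\newcommand{\id}{\operatorname{id}}
\newcommand{\tor}{\operatorname{t}}

\begin{document}

\title{Torsion higher Chow cycles modulo infinitely many primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $d\geq6$ we exhibit one product $X$ of $d$ complex elliptic curves with the following property. For every prime $\ell\equiv5\pmod 6$, every $p\geq0$ and every $p+4\leq c\leq d-2$, the $\ell$-torsion of $\CH^c(X,p)$ has infinite image in $\CH^c(X,p)/\ell$. In earlier examples the variety depends on the prime and has torsion in its cohomology. Our cycles arise from the vanishing of a Hecke correspondence, and they are detected in characteristic $\ell$.
\end{abstract}

\maketitle

\section{Introduction}

For an abelian group $G$ and an integer $n\geq2$, put
$$\tor_n(G):=G[n]/nG[n^2]=\im(G[n]\to G/n).$$
We study this group when $G=\CH^c(X,p)$ is a higher Chow group of a smooth complex projective variety $X$.

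Using work of Bloch and Esnault \cite{BE}, Schoen \cite{Schoen02} proved that $\CH^2(X)/\ell$ can be infinite. Totaro \cite{Totaro}, following Rosenschon and Srinivas \cite{RS}, found a threefold for which this happens for all primes $\ell$ at once; see also \cite{Diaz,Scavia}. Its product with a very general elliptic curve has infinite $\ell$-torsion in $\CH^3$ for all $\ell$; see \cite{Schoen00,Totaro}. These torsion cycles are divisible, so they vanish in $\tor_\ell$.

The first varieties with $\tor_n(\CH^3(X))$ infinite are due to Schreieder \cite{Schreieder} for $n=2$ and to Alexandrou \cite{Alexandrou} in general. Alexandrou and Zhou \cite[Theorem 1.1]{AZ} then showed that for each $p\geq1$ and $n\geq2$ there is a variety $X$ of dimension $p+4$ such that $\tor_n(\CH^{p+3}(X,p))$ has infinitely many elements of order $n$. Further examples with $n=2$ are given in \cite{Hu}.

In all these results $X$ is chosen after $n$. The cycles are products with a class of order $n$ on a surface whose N\'eron--Severi group has $n$-torsion. Since cohomology is finitely generated, such a construction reaches only finitely many $n$ on a given variety. We show that one variety can serve for infinitely many $n$, and that no torsion in cohomology is needed.

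Let $E_0$ be the Fermat cubic, and let $E_1,E_2,\ldots$ be complex elliptic curves whose $j$-invariants are algebraically independent over $\Q$. For $d\geq6$ consider the abelian $d$-fold
$$X_d:=E_0^3\times E_1^2\times E_2\times\cdots\times E_{d-4}.$$

\begin{theorem}\label{thm:main}
Let $p\geq0$ and $X=X_{p+6}$. For every squarefree integer $n\geq2$ whose prime factors are congruent to $5$ modulo $6$, the group
$$\CH^{p+4}(X,p)[n]/n\CH^{p+4}(X,p)[n^2]$$
has infinitely many elements of order $n$.
\end{theorem}

The case $p=0$ is included, so we also obtain a statement about Griffiths groups.

\begin{corollary}\label{cor:main}
Let $d\geq6$ and let $n$ be as in Theorem \ref{thm:main}. Then $\bigoplus_{\mathbb N}\Z/n$ is a direct summand of $\CH^c(X_d,p)$ for all $p\geq0$ and $p+4\leq c\leq d-2$. It is also a direct summand of $\Griff^c(X_d)$ for $4\leq c\leq d-2$.
\end{corollary}

In particular, the torsion of these groups has unbounded exponent even modulo its maximal divisible subgroup. To our knowledge, no such example was known for any $p$.

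Theorem \ref{thm:main} does not contain \cite[Theorem 1.1]{AZ}. The dimension is $p+6$ instead of $p+4$, and we reach a set of primes of density $1/2$. We do not know whether one variety can work for all $n$, or whether infinitely many primes are possible in dimension $p+4$.

The proof uses the self-fibre product $W$ of the Hesse pencil, which Schoen related to $E_0^3$; see \cite{Schoen02,Scavia}. Its smooth fibres are squares of elliptic curves. For $\ell\equiv5\pmod6$, the Hecke correspondence of index $\ell$ vanishes on the transcendental motive of $W$. For a suitable elliptic curve $A$, we construct a cycle on $A^2\times E_1^2\times E_2$ whose push-forward along each of the $\ell+1$ isogenies of degree $\ell$ out of $A$ is divisible by $\ell$. Dividing the Hecke relation by $\ell$ term by term gives an $\ell$-torsion class on $W\times E_1^2\times E_2$.

To see that this class is not divisible, we reduce modulo $\ell$ and use logarithmic differential forms. This idea goes back to \cite{BE}, although we do not use their theorem. In the reduction, $\ell$ of the isogenies coincide and their terms cancel. The remaining term is detected by two injectivity results, the first of which relies on $W$ being \emph{non-ordinary} at $\ell$. As in Nori's work \cite{Nori}, auxiliary isogenies then produce infinitely many classes.

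Section \ref{sec:prelim} contains preliminaries. We prove the Hecke relation in \S\ref{sec:hecke} and the injectivity results in \S\ref{sec:inj}. The cycles are constructed in \S\ref{sec:construction}, and Theorem \ref{thm:main} and Corollary \ref{cor:main} are deduced in \S\ref{sec:main}.

\subsection{Notation}
Throughout, $\ell\equiv5\pmod6$ is a prime and $\zeta$ is a primitive cube root of unity. In \S\S\ref{sec:prelim}--\ref{sec:construction}, Chow groups are tensored with $\Z_\ell$. This changes neither $\CH/\ell$ nor $\tor_\ell(\CH)$. A morphism or correspondence defined on some factors of a product acts as the identity on the others.

We write $\sim$ for algebraic equivalence. Over an algebraically closed field, the algebraically trivial classes form a divisible group. Hence
\begin{equation}\label{eq:alg}
\ell z\sim0\quad\Longrightarrow\quad (z\bmod\ell)\in\tor_\ell(\CH).
\end{equation}

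\section{Preliminaries}\label{sec:prelim}

\subsection{Logarithmic cohomology}\label{subsec:log}
Let $V$ be a smooth projective variety over an algebraically closed field of characteristic $\ell$. We write $Z\Omega^j_V$ and $B\Omega^j_V$ for the sheaves of closed and of locally exact forms. The Cartier operator $\Ca:Z\Omega^j_V\to\Omega^j_V$ has kernel $B\Omega^j_V$. Let $\Omega^j_{V,\log}$ be the kernel of $1-\Ca$ on the \'etale site, and put
$$H^i(V,j):=H^i(V_{\text{\'et}},\Omega^j_{V,\log}).$$
We use the following standard facts; see \cite[Chapter II]{Gros}.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} These $\F_\ell$-vector spaces have pull-backs, cup products and Gysin maps, satisfying the projection formula. There are compatible cycle maps $\CH^c(V)\to H^c(V,c)$. Thus Chow correspondences act, compatibly with composition and exterior products.
\item\label{L2} For a generically finite morphism, the Gysin map on logarithmic forms of top degree is the restriction of the trace map.
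\item\label{L3} Let $i:D\hookrightarrow V$ be a smooth divisor. Under the inclusions $\Omega_{\log}\subset Z\Omega$, the map $i_*$ is compatible up to sign with the connecting map of the residue sequence
$$0\to Z\Omega^j_V\to Z\Omega^j_V(\log D)\to Z\Omega^{j-1}_D\to0.$$
\end{enumerate}

For an ordinary elliptic curve $E$, the groups $H^0(E,1)$ and $H^1(E,0)$ have order $\ell$ and are dual to each other. We denote dual generators by $\omega\in H^0(E,1)$ and $\eta\in H^1(E,0)$. Their images span $H^0(E,\Omega^1)$ and $H^1(E,\cO)$. An isogeny of degree prime to $\ell$ induces isomorphisms on both groups. If $F$ is a purely inseparable isogeny, then $F^*$ is an isomorphism on $H^1(-,0)$. By duality, $F_*$ is then an isomorphism on $H^0(-,1)$.

\subsection{Curves in triple products}
Let $D$ be a smooth projective curve, possibly disconnected, over an algebraically closed field. For morphisms $x_i:D\to A_i$ to three elliptic curves, put
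$$\langle x_1,x_2,x_3\rangle_D:=\frac18\sum_{e_i=\pm1}e_1e_2e_3\,(e_1x_1,e_2x_2,e_3x_3)_*[D]\in\CH_1(A_1\times A_2\times A_3).$$
This is the part of $(x_1,x_2,x_3)_*[D]$ which is odd in each variable. It is compatible with push-forward along homomorphisms of the $A_i$. Replacing $D$ by a cover of degree $m$ multiplies it by $m$.

\begin{lemma}\label{lem:symbol}
The class $\langle x_1,x_2,x_3\rangle_D$ is additive in each $x_i$. Moreover, $\langle x,x,u\rangle_D\sim0$ for all $x:D\to A$ and $u:D\to C$.
\end{lemma}
\begin{proof}
For $x:D\to A_1$ let $g(x):=[\Gamma_x]-[\Gamma_{-x}]\in\CH^1(D\times A_1)$. The symbol is the image of $g(x_1)$ under a correspondence which depends only on $x_2$ and $x_3$. The divisor class $g(x+x')-g(x)-g(x')$ is trivial on the fibres over $D$, so it is pulled back from $D$. It is therefore both even and odd in $A_1$, and hence zero.

The class $\langle x,x,u\rangle_D$ is the image of $\theta:=(x,u)_*[D]\in\CH^1(A\times C)$ under a correspondence. This image changes sign when $\theta$ is replaced by $[-1]_*\theta$. Since $[-1]_*\theta\sim\theta$, it is algebraically trivial.
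\end{proof}

\section{A Hecke relation}\label{sec:hecke}

Let $\cE\to\PP^1$ be the Hesse pencil
$$\Phi_s(x):=x_0^3+x_1^3+x_2^3-s\,x_0x_1x_2=0$$
over $\Z[\zeta,1/6]$, with zero section $(0:1:-1)$. Fix a basis of its $3$-torsion sections whose first member is $(0:1:-\zeta)$. Over $U:=\PP^1\setminus\{s^3=27,\infty\}$, this is the universal elliptic curve with a symplectic level $3$ structure. The four singular fibres are triangles.

Let $W$ be the blow-up of $\cE\times_{\PP^1}\cE$ at its nodes. It is smooth and projective over $\Z[\zeta,1/6]$; see \cite[\S\S3 and 5]{Scavia}. For $b\in U$ we write $i_b:W_b=\cE_b\times\cE_b\hookrightarrow W$.

Let $\omega_1,\omega_2$ be the relative $1$-forms on the two factors given by the Poincar\'e residue. The form
$$\Omega:=\omega_1\wedge\omega_2\wedge ds$$
generates the dualizing sheaf of the complete intersection $\cE\times_{\PP^1}\cE\subset\PP^2\times\PP^2\times\PP^1$, and it is regular on $W$. The substitution $(x_0,s)\mapsto(\zeta x_0,\zeta^{-1}s)$ induces an automorphism $\sigma$ of $W$ with $\sigma^*\Omega=\zeta\Omega$.

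The group $G=((\Z/3)^2\rtimes\{\pm1\})^2\rtimes S_2$ acts on $W$ over $\PP^1$. Let $\chi$ be the character which is trivial on translations and equals $-1$ on the two inversions and on the exchange of factors. Let $\eps\in\Z[1/6][G]$ be its idempotent, which commutes with $\sigma$, and put $M:=(W,\eps)$. By Scholl \cite[Theorem 1.2.1]{Scholl}, the total cohomology of $M_\C$ is the parabolic cohomology of weight $4$ for $\Gamma(3)$. As $\dim S_4(\Gamma(3))=1$, the only non-zero Hodge numbers of $M$ are
\begin{equation}\label{eq:hodge}
h^{3,0}(M)=h^{0,3}(M)=1.
\end{equation}

Put $\Lambda:=\Z_\ell[\zeta]$. We fix an embedding $\Lambda\subset\C$, so that Chow motives over $\overline\Q$ with coefficients in $\Lambda$ have Hodge numbers. We write $\LL$ for the Lefschetz motive and $\Sym^2$ for the invariants under the geometric exchange of factors. Complex multiplication by $\zeta$ gives an eigenspace decomposition $h^1(E_0)=L\oplus L'$.

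\begin{lemma}\label{lem:motive}
Over $\overline\Q$ and with coefficients in $\Lambda$, we have
$$M\cong L^{\otimes3}\oplus L'^{\otimes3},\qquad \Sym^2M\cong\LL^3,\qquad (1+\sigma+\sigma^2)\eps=0.$$
In particular, $M$ is a direct summand of $h(E_0^3)$. Moreover, $\eps H^1(W_\kappa,\Omega^2)=0$ for every algebraically closed field $\kappa$ of characteristic $\ell$.
\end{lemma}
\begin{proof}
Call a motive \emph{elementary} if it has a local endomorphism ring and non-zero cohomology. By the Krull--Schmidt theorem, a direct summand of a finite sum of elementary motives is isomorphic to a partial sum. The motive of a curve $Z$ is such a finite sum. Indeed, $\End(h^1(Z))=\End(JZ)\otimes\Lambda$ is finite over the complete ring $\Lambda$ and acts faithfully on $H^1(Z,\C)$.

The symmetric square of $E_0$ is a $\PP^1$-bundle over $E_0$. Hence $\Sym^2h^1(E_0)$ is a summand of $h(E_0)\oplus (h(E_0)\otimes\LL)$, and its Hodge numbers show that it is $\LL$. Since $\LL$ is indecomposable, we get $L\otimes L'\cong\LL$ and $\Sym^2L=\Sym^2L'=0$. Thus $h(E_0^3)$ is a sum of invertible, hence elementary, motives.

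We next recall Schoen's rational map $E_0^3\dashrightarrow W$; cf. \cite[\S10]{Schoen02}. Write $E_0$ as $u^3+v^3+1=0$, and send $(u_i,v_i)_{i=1,2,3}$ to
$$\bigl((u_1v_2:u_2v_3:u_3v_1),\ (v_1u_2:v_2u_3:v_3u_1)\bigr).$$
The two triples have the same product and the same sum of cubes, so they lie on the same member of the pencil. The fibre through a general point consists of the points $(\alpha\xi^iu_i,\beta\xi^{-i}v_i)_i$ with $\alpha,\beta,\xi\in\mu_3$. So the map is dominant of degree $27$.

Resolve it by blowing up points and smooth curves. As $27\in\Lambda^*$, the motive $M$ is a summand of the sum of $h(E_0^3)$, of Tate motives and of motives $h(Z)\otimes\LL$ with $Z$ a curve. The only elementary summands here with non-zero $h^{3,0}$ or $h^{0,3}$ are $L^{\otimes3}$ and $L'^{\otimes3}$. With \eqref{eq:hodge}, this proves the first isomorphism.

The second follows, because the exchange of factors acts by $(-1)^3$ on the tensor squares of $L^{\otimes3}$ and $L'^{\otimes3}$. The projector $\frac13(1+\sigma+\sigma^2)\eps$ defines a summand of $M$ without cohomology, so it is zero.

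Finally, the first isomorphism specializes to characteristic $\ell$ by \cite[\S20.3]{Fulton}, and Chow correspondences act on Hodge cohomology there by \cite{CR}. The motive $L^{\otimes3}\oplus L'^{\otimes3}$ is the part of $h(E_0^3)$ on which $\mu_3^3$ acts through $(\zeta_1\zeta_2\zeta_3)^{\pm1}$. By the K\"unneth formula, these characters do not occur in $H^1(E_0^3,\Omega^2)$.
\end{proof}

\begin{lemma}\label{lem:boundary}
For every variety $V$ over $\overline\Q$, the restriction $\eps\CH_*(W\times V)\to\CH_*(W_U\times V)$ is injective.
\end{lemma}
\begin{proof}
A singular fibre of $W$ is stratified by exceptional quadrics and by tori of dimension one and two, and $G$ permutes the strata. By localization, it suffices to find for each stratum $O$ an element $g\in G$ with $\chi(g)=-1$ which stabilizes $O$ and acts trivially on $\CH_*(O\times V)$.

A torus is stabilized by an inversion composed with a translation. This element acts trivially because $\CH_*(O\times V)$ is generated by pull-backs from $V$. The quadrics in a fibre form one orbit. Over a node on the diagonal, the quadric has equation $x_1y_1=x_2y_2$, and the exchange of factors preserves both rulings.
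\end{proof}

Call an isogeny $\phi:\cE_b\to\cE_{b'}$ of degree $\ell$ \emph{admissible} if its matrix on the $3$-torsion is $\operatorname{diag}(1,-1)$. Since $\ell\equiv-1\pmod3$, each subgroup of order $\ell$ of $\cE_b$ is the kernel of exactly one admissible isogeny.

\begin{proposition}\label{prop:hecke}
Let $b$ be a point of $U$ over an algebraically closed field of characteristic zero. Then
$$\sum_{\phi}\eps\circ i_{b'}\circ(\phi\times\phi)=0\in\CH^3(W_b\times W),$$
where $\phi:\cE_b\to\cE_{b'}$ runs through the $\ell+1$ admissible isogenies out of $\cE_b$.
\end{proposition}

Relations among Hecke correspondences in Chow groups are also studied in \cite{Du}. We need this one with $\Z_\ell$-coefficients, and we prove it directly.

\begin{proof}
Over $\overline\Q$, the admissible isogenies are parametrized by a curve $Y$ which is finite \'etale over $U$. Let $T\subset W\times W$ be the closure of the union of the graphs of the maps $\phi\times\phi$. The sum in question is $\eps\circ T\circ i_b$, so it suffices to show $\eps T=0$. We may extend coefficients to $\Lambda$. Note that $T$ commutes with $\eps$.

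First, $\eps T$ is cohomologically trivial. The automorphism $\sigma$ acts on the $3$-torsion sections by a unipotent upper triangular matrix, which gives $\sigma T=T\sigma^{-1}$. Now $T$ preserves the two lines $H^{3,0}(M)$ and $H^{0,3}(M)$, and $\sigma$ acts on each by a primitive cube root of unity. Hence $T$ is zero on both.

Second, $\eps T=\eps T\eps$ is equal to its transpose. By Lemma \ref{lem:boundary}, applied to both factors, we may check this on $W_U\times W_U$. There, $T$ is the push-forward of $\Gamma_\phi\times_Y\Gamma_\phi$, where $\Gamma_\phi$ is the graph of the universal admissible isogeny. This graph is a divisor in a product of two elliptic curves over $Y$, and in $\eps T\eps$ we may replace it by its part which is odd in both variables.

These odd parts agree for ${}^t\Gamma_\phi$ and $-\Gamma_{-\hat\phi}$, where $\hat\phi$ is the dual isogeny. Indeed, on each fibre both correspond to $\hat\phi$ in the summand $\Hom(\cE_{b'},\cE_b)$ of the Picard group. Their difference thus comes from $Y$, so it is even and odd, hence zero. Finally, $\phi\mapsto-\hat\phi$ is an involution of $Y$, and the two signs cancel in the fibre square. This proves the symmetry.

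It follows that $\eps T$ lies in $\Hom(\LL^3,\Sym^2M)$. By Lemma \ref{lem:motive}, this group is $\Lambda$ and injects into cohomology. Hence $\eps T=0$.
\end{proof}

\section{Injectivity results}\label{sec:inj}

In this section we work over an algebraically closed field $\kappa$ of transcendence degree one over $\F_\ell$.

\subsection{Gysin maps of the fibres of $W$}
Let $b\in\kappa\setminus\overline\F_\ell$. The curve $\cE_b$ is ordinary.

\begin{lemma}\label{lem:cartier}
The kernel of $\Ca$ on $H^0(W,\Omega^3_W(2W_b))$ is $\kappa\Omega$.
\end{lemma}
\begin{proof}
Every section has the form $r\Omega$ with $r=r_0+r_1(s-b)^{-1}+r_2(s-b)^{-2}$ and $r_i\in\kappa$. Let
$$f(s):=\sum_{0\leq3i\leq\ell-2}\frac{(\ell-1)!}{i!^3\,(\ell-1-3i)!}\,(-s)^{\ell-1-3i}\in\F_\ell[s]$$
be the Hasse invariant, that is, the coefficient of $(x_0x_1x_2)^{\ell-1}$ in $\Phi_s^{\ell-1}$. The Cartier operator commutes with Poincar\'e residues and satisfies $\Ca(\theta/\Phi)=\Ca(\Phi^{\ell-1}\theta)/\Phi$. For degree reasons, the only monomial of $\Phi_s(x)^{\ell-1}\Phi_s(y)^{\ell-1}$ which contributes is $(x_0x_1x_2y_0y_1y_2)^{\ell-1}$. Therefore
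$$\Ca(r\Omega)=\omega_1\wedge\omega_2\wedge\Ca(rf^2\,ds).$$

Write $f^2=\sum e_is^i$ and put $g:=\sum_{i\geq\ell}e_is^{i-\ell}$, a polynomial of degree $\ell-2$. We have $f=sf_1(s^3)$ with $f_1(0)\neq0$ and $\deg f_1=(\ell-2)/3$. So all roots of $f^2$ have multiplicity less than $\ell$, and $e_i=0$ unless $i\equiv2\pmod3$. In particular $e_{\ell-1}=0$. As $\deg f^2=2\ell-2$, this gives $\Ca(\Omega)=0$.

Conversely, assume $\Ca(r\Omega)=0$. Then $rf^2ds$ is exact. Its residue at $b$ vanishes, and so does the coefficient of $s^{\ell-1}ds$ in its expansion at infinity. These two conditions read
$$r_1f^2(b)+r_2(f^2)'(b)=0,\qquad r_1g(b)+r_2g'(b)=0.$$
The function $g/f^2$ is non-constant and all its poles have order less than $\ell$. So it is not an $\ell$-th power, and the Wronskian $f^2g'-(f^2)'g\in\F_\ell[s]$ is non-zero. Since $b$ is transcendental, we conclude that $r_1=r_2=0$.
\end{proof}

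\begin{proposition}\label{prop:gysin}
The connecting map $\eps H^1(W_b,Z\Omega^1_{W_b})\to H^2(W,Z\Omega^2_W)$ of the residue sequence is injective.
\end{proposition}
\begin{proof}
Put $D:=W_b$. All sequences below are $G$-equivariant, and taking $\eps$-parts is exact. The space $\eps H^1(D,\Omega^1_D)$ is a line, spanned by the image of $\eps(\eta\times\omega)$. Since $\eps H^1(W,\Omega^2_W)=0$ by Lemma \ref{lem:motive}, the residue map shows that $\eps H^1(W,\Omega^2_W(\log D))$ has dimension at most one. Consider the exact sequence
$$0\to\Omega^2_W(\log D)\to\Omega^2_W(D)\to\Omega^2_D\otimes\cO_W(D)\to0.$$
If $\theta$ is a global section of $\Omega^2_W(D)$, then $d\theta$ is regular by Lemma \ref{lem:cartier}, so $\theta$ has logarithmic poles. The connecting map is therefore injective on $H^0(D,\Omega^2_D\otimes\cO_W(D))$. This space is a line on which $\eps$ is the identity, so it maps onto $\eps H^1(W,\Omega^2_W(\log D))$. Hence
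\begin{equation}\label{eq:zero}
\eps H^1(W,\Omega^2_W(\log D))\to H^1(W,\Omega^2_W(D))\quad\text{is zero.}
\end{equation}

A closed form with a simple pole along $D$ has logarithmic poles. So, with $\mathcal B:=d(\Omega^2_W(D))\subset\Omega^3_W(2D)$, we have an exact sequence
$$0\to Z\Omega^2_W(\log D)\to\Omega^2_W(D)\to\mathcal B\to0.$$
It contains the exact sequence $0\to Z\Omega^2_W\to\Omega^2_W\to B\Omega^3_W\to0$, and Lemma \ref{lem:cartier} gives $H^0(W,\mathcal B)=\kappa\Omega=H^0(W,B\Omega^3_W)$.

By \eqref{eq:zero}, every class in $\eps H^1(W,Z\Omega^2_W(\log D))$ comes from $H^0(W,\mathcal B)$. It therefore comes from $H^1(W,Z\Omega^2_W)$, and its residue is zero. This is equivalent to the assertion.
\end{proof}

Put $c_b:=\eps\,i_{b*}(\eta\times\omega)\in H^2(W,2)$.

\begin{corollary}\label{cor:finite}
The classes $c_b$ are non-zero, and the map $b\mapsto\F_\ell c_b$ on $\kappa\setminus\overline\F_\ell$ has finite fibres.
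\end{corollary}
\begin{proof}
Let $\lambda_b$ be the image of $\F_\ell c_b$ in
$$H^2(W,Z\Omega^2_W)=H_0\otimes_{\overline\F_\ell}\kappa,\qquad H_0:=H^2(W_{\overline\F_\ell},Z\Omega^2).$$
It is non-zero by \ref{L3} and Proposition \ref{prop:gysin}. The group $\operatorname{Aut}(\kappa/\overline\F_\ell)$ acts transitively on $\kappa\setminus\overline\F_\ell$, and each of its elements $\tau$ satisfies $\tau\lambda_b=\lambda_{\tau b}$.

Suppose that $\lambda_b\subset H_0$. Then $\lambda_b=\lambda_{\zeta^{-1}b}=\sigma_*\lambda_b$. By the specialization of Lemma \ref{lem:motive}, $\sigma_*$ acts on this $\F_\ell$-line by a root of $x^2+x+1$. This is impossible, as $\ell\equiv2\pmod3$.

So a generator of $\lambda_b$ has a transcendental coordinate $\theta$ with respect to a basis of $H_0$. Then $b$ is algebraic over $\overline\F_\ell(\theta)$. If $\lambda_{\tau b}=\lambda_b$, then $\tau\theta\in\F_\ell^*\theta$, which leaves finitely many possibilities for $\tau b$.
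\end{proof}

\begin{remark}
For $\ell=5$ one has $f=s^4+s$ and $g=s^3+2$, and the Wronskian equals $f$. In general, the proof of Proposition \ref{prop:gysin} applies to every ordinary $b\in U$ at which the Wronskian does not vanish. If such a point lies in $\overline\F_\ell$, then $c_b$ is the class of a complex multiplication cycle, which is therefore not divisible by $\ell$. We point out that this disagrees with the assertion of \cite{Gregory} that torsion cycles of codimension two on supersingular abelian varieties are algebraically trivial. Only transcendental $b$ are used below.
\end{remark}

\subsection{Restriction to a geometric generic fibre}
Let $S^\circ\to\PP^1$ be a flat projective family of connected nodal curves with smooth generic fibre. Let $S\to S^\circ$ be the minimal resolution, and let $C$ be the geometric generic fibre.

\begin{theorem}\label{thm:generic}
Let $V$ be a smooth projective variety over $\kappa$ and let $Z\in\CH^c(V\times S)$. If the restriction of $Z$ to $V\times C$ is divisible by $\ell$, then $Z_*:H^0(S,2)\to H^{c-2}(V,c)$ is zero.
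\end{theorem}
\begin{proof}
The divisibility holds over a finite, possibly inseparable, extension of $\kappa(\PP^1)$. Let $g:R\to\PP^1$ be the corresponding cover by a smooth projective curve. Choose a resolution $S'$ of $S^\circ\times_{\PP^1}R$ which admits a morphism $\pi:S'\to S$ over $S^\circ$ and whose fibres over $R$ have smooth components.

By localization, $\pi^*Z$ is congruent modulo $\ell$ to a sum of push-forwards of cycles on $V\times D_m$, where the $D_m\subset S'$ are components of fibres. A $2$-form restricts to zero on a curve. So \ref{L1} gives
$$Z_*(\pi_*\omega')=(\pi^*Z)_*\omega'=0\qquad\text{for all }\omega'\in H^0(S',2).$$
It remains to show that $\pi_*:H^0(S',2)\to H^0(S,2)$ is onto.

The sheaf $g_*\cO_R$ is a sum of line bundles and has $h^0=1$. Hence $\cO_{\PP^1}\to g_*\cO_R$ splits. The surfaces $S^\circ$ and $S^\circ\times_{\PP^1}R$ have only singularities of type $xy=t^m$, which are rational. So
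$$\pi^*:H^2(S,\cO)=H^2(S^\circ,\cO)\to H^2(S^\circ\times_{\PP^1}R,\cO)=H^2(S',\cO)$$
is injective. By Serre duality, the trace $H^0(S',\Omega^2)\to H^0(S,\Omega^2)$ is onto. It commutes with $\Ca$, which is dual to Frobenius. Its kernel is a finite-dimensional space over an algebraically closed field, so $1-\Ca$ is surjective on it. The trace is therefore onto on $\Ca$-fixed forms, and we conclude by \ref{L2}.
\end{proof}

\section{Construction}\label{sec:construction}

Let $j$ and $t$ be variables, and put $k:=\overline{\Q(j)}\subset K:=\overline{\Q(j,t)}$. Extend the $\ell$-adic Gauss valuation of $\Q(j,t)$ to $K$. The residue field $\kappa$ of $k$ is an algebraic closure of $\F_\ell(j)$, and that of $K$ is an algebraic closure of $\kappa(t)$. The valuation ring is a union of discrete valuation rings, so the specialization maps of \cite[\S20.3]{Fulton} are defined. We denote reduction by a bar.

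\subsection{The isogenies}
Let $E$ be the elliptic curve over $k$ with invariant $j$. It has good ordinary reduction. Let $A$ be the quotient of $E$ by a subgroup of order $\ell$ on which reduction is injective. The dual isogeny
$$\phi_\infty:A\to A_\infty:=E$$
reduces to a purely inseparable isogeny $F$. Choose a basis $P,Q$ of $A[\ell]$ such that $Q$ generates $\ker\phi_\infty$. Then $\bar Q=0$ and $\bar P\neq0$. The other isogenies of degree $\ell$ are
$$\phi_a:A\to A_a:=A/\langle P+aQ\rangle,\qquad 0\leq a\leq\ell-1.$$
They all reduce to the same \'etale isogeny $\bar\phi:\bar A\to\bar A/\langle\bar P\rangle$.

\subsection{The curves}\label{subsec:curves}
We use a genus three curve with three elliptic quotients, as in \cite{BST,Diaz}. For $i=0,1$, write $A_i$ in Legendre form $y_i^2=x_i(x_i-1)(x_i-\lambda_i)$, where $\lambda_i$ and $1-\lambda_i$ are units. Put $B:=A_0\times A_1$, and let $D$ be the normalization of the curve $x_0=t^2x_1$ in $B_K$. The formulas $x=x_1$ and $y=y_0y_1/(tx_1)$ define a double cover $u:D\to C$ of the elliptic curve
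\begin{equation}\label{eq:C}
C:\ y^2=(t^2x-1)(t^2x-\lambda_0)(x-1)(x-\lambda_1),
\end{equation}
with origin $(1,0)$. The curve $D$ is a $(\Z/2)^2$-cover of the $x$-line, and its six branch points have distinct reductions. So $D$, $C$ and the maps $D\to B$ and $D\to C$ have good reduction.

Equation \eqref{eq:C} also defines a double cover of $\PP^1_x\times\PP^1_t$ branched in bidegree $(4,4)$, both over $k$ and over $\kappa$. For no $t\in\PP^1$ do three of the points $t^{-2},\lambda_0t^{-2},1,\lambda_1$ coincide. So all fibres over $\PP^1_t$ are nodal. The fibre at $t=0$ is singular, which shows that $j(C)$ is transcendental over $k$.

The isogeny
$$\rho:A^2\to B,\qquad(v,w)\mapsto(\phi_0(v),\phi_1(v+w)),$$
is \'etale over the valuation ring, and its kernel contains $(P,Q)$. Put $\tilde D:=D\times_BA^2$, with its maps $v,w:\tilde D\to A$ and $u:\tilde D\to C$. Let $D'$ be the quotient of $\tilde D$ by translation by $(P,Q)$. Both curves have good reduction, and $\tilde D\to D'$ is \'etale of degree $\ell$.

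The key point is that $\phi_a(v+aw)$ descends to $D'$ for \emph{every} $0\leq a\leq\ell-1$, as do $\phi_\infty w$ and $u$. We put
\begin{align*}
\gamma&:=\langle v,\phi_\infty w,u\rangle_{\tilde D}\in\CH_1(A\times E\times C),\\
\gamma_a&:=\langle\phi_a(v+aw),\phi_\infty w,u\rangle_{D'}\in\CH_1(A_a\times E\times C).
\end{align*}

\begin{lemma}\label{lem:gamma}
For $0\leq a\leq\ell-1$ we have $\phi_{a*}\gamma\sim\ell\gamma_a$. Moreover, $\sum_{a=0}^{\ell-1}\bar\gamma_a$ is divisible by $\ell$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:symbol},
$$\ell\gamma_a=\langle\phi_a(v+aw),\phi_\infty w,u\rangle_{\tilde D}=\phi_{a*}\gamma+a\,(\phi_a\times\phi_\infty)_*\langle w,w,u\rangle_{\tilde D}\sim\phi_{a*}\gamma.$$
Since $\bar Q=0$, the map $w$ descends to $\bar D'$. Hence $\bar\gamma_a=\bar\gamma_0+a\langle\bar\phi w,Fw,u\rangle_{\bar D'}$. The second claim follows because $\ell$ divides $\sum_a a$.
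\end{proof}

\subsection{The torsion cycles}
Put $\delta:=(\id,\phi_\infty)_*[A]\in\CH_1(A\times E)$ and $\delta_a:=\phi_{a*}\delta$ for $0\leq a\leq\ell-1$. The $\delta_a$ all have the same reduction. We also have
\begin{equation}\label{eq:delta}
\phi_{\infty*}\delta=\ell\Delta,
\end{equation}
where $\Delta$ is the diagonal of $E$.

Let $b\in U(k)$ and let $\psi:A\to\cE_b$ be an isogeny of degree prime to $\ell$. For $a\in\{0,\ldots,\ell-1,\infty\}$, let $\cE_b\to\cE_{b_a}$ be the admissible isogeny with kernel $\psi(\ker\phi_a)$. Then $\psi$ induces an isogeny $\psi_a:A_a\to\cE_{b_a}$, and we put
$$\iota_a:=i_{b_a}\circ(\psi_a\times\psi_a):A_a^2\to W.$$
By the modular interpretation of $U$, these maps extend over the valuation ring. For $a\neq\infty$ the kernels have the same reduction, so the maps $\bar\iota_a$ coincide.

We identify $(A_a\times E)\times(A_a\times E\times C)$ with $A_a^2\times E^2\times C$ and define
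$$z_\psi:=\eps\,\iota_{\infty*}(\Delta\times\phi_{\infty*}\gamma)+\sum_{a=0}^{\ell-1}\eps\,\iota_{a*}(\delta_a\times\gamma_a)\in\eps\CH^4(W\times E^2\times C).$$

\begin{proposition}\label{prop:torsion}
We have $\ell z_\psi\sim0$, and
$$\bar z_\psi\equiv\eps\,\bar\iota_{\infty*}(\Delta\times F_*\bar\gamma)\pmod\ell.$$
\end{proposition}
\begin{proof}
Lemma \ref{lem:gamma} and \eqref{eq:delta} give
$$\ell z_\psi\sim\sum_{a\in\{0,\ldots,\ell-1,\infty\}}\eps\,\iota_{a*}(\phi_a\times\phi_a)_*(\delta\times\gamma).$$
The right side is obtained by applying the correspondence of Proposition \ref{prop:hecke} to $(\psi\times\psi)_*(\delta\times\gamma)$, so it is zero. The terms of $z_\psi$ with $a\neq\infty$ reduce to $\eps\,\bar\iota_{0*}(\bar\delta_0\times\sum_a\bar\gamma_a)$, which is divisible by $\ell$ by Lemma \ref{lem:gamma}.
\end{proof}

\begin{proposition}\label{prop:distinct}
The classes $z_\psi$ take infinitely many values modulo $\ell$.
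\end{proposition}
\begin{proof}
It suffices to prove this for their reductions. We work in characteristic $\ell$ and omit the bars.

Let $S$ be the minimal resolution of the double cover of $\PP^1\times\PP^1$ over $\kappa$ given by \eqref{eq:C}. By \S\ref{subsec:curves}, Theorem \ref{thm:generic} applies to $S\to\PP^1_t$. Choose a smooth projective surface $\Sigma$ with function field $\kappa(B)(t)$, where $t^2=x_0/x_1$, such that the natural maps $q:\Sigma\to B$ and $r:\Sigma\to S$ are morphisms. Both have degree two, and the geometric generic fibre of $\Sigma\to\PP^1_t$ is $D$. Let $\Gamma\in\CH^2(E^2\times S)$ be the part of
$$(F\times F)_*\,\rho^*\,(q,r)_*[\Sigma]$$
which is odd in each factor $E$ and odd under $y\mapsto-y$ on $S$. Its restriction to $E^2\times C$ is $\langle Fv,Fw,u\rangle_{\tilde D}=F_*\gamma$.

The form $dt\wedge dx/y$ is regular on $S$, and
$$q^*\Bigl(\frac{dx_0}{y_0}\wedge\frac{dx_1}{y_1}\Bigr)=2\,r^*\Bigl(\frac{dt\wedge dx}{y}\Bigr).$$
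Let $\omega_B$ be a generator of $H^0(B,2)\cong\F_\ell$. By this formula, $q^*\omega_B=r^*\omega_S$ for a regular form $\omega_S$ on $S$, which is odd in $y$. As $r$ is separable, $\omega_S$ is fixed by $\Ca$, so it lies in $H^0(S,2)$.

Now $q_*r^*\omega_S=2\omega_B$. The form $\rho^*\omega_B$ is non-zero because $\rho$ is \'etale, and $F_*$ is an isomorphism on $H^0(-,1)$ by \S\ref{subsec:log}. All these forms are odd. Hence
\begin{equation}\label{eq:Gamma}
\Gamma_*\omega_S=e\cdot\omega\times\omega\in H^0(E^2,2)\qquad\text{for some }e\in\F_\ell^*.
\end{equation}

Put $Z_\psi:=\eps\,\iota_{\infty*}(\Delta\times\Gamma)\in\CH^4(W\times E^2\times S)$. By Proposition \ref{prop:torsion}, its restriction to $W\times E^2\times C$ is congruent to $z_\psi$ modulo $\ell$. The surface $S$ does not depend on $\psi$. So Theorem \ref{thm:generic}, applied to differences $Z_\psi-Z_{\psi'}$, shows that $z_\psi\bmod\ell$ determines the class
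$$\operatorname{pr}_{W*}\bigl(Z_{\psi*}\omega_S\cup\operatorname{pr}_{E^2}^*(\eta\times\eta)\bigr)\in H^2(W,2).$$
Here the first $\eta$ is contracted with $\Delta$, which returns $\eta$. The second is contracted with the second factor of \eqref{eq:Gamma}, which leaves $e\,\omega$. The class is therefore $\pm e\cdot\eps\,\iota_{\infty*}(\eta\times\omega)$. Since $\psi_\infty$ has degree prime to $\ell$, it generates $\F_\ell c_{b_\infty}$.

Finally, let $\psi$ have cyclic kernel of order $2^m$, for $m\geq1$. Then $\cE_{b_\infty}$ is a quotient of $E$ by a cyclic group of order $2^m$. As $j(E)$ is transcendental over $\F_\ell$, we have $\End(E)=\Z$. So these curves are pairwise non-isomorphic, and the points $b_\infty$ are distinct elements of $\kappa\setminus\overline\F_\ell$. By Corollary \ref{cor:finite}, they give infinitely many lines $\F_\ell c_{b_\infty}$.
\end{proof}

\section{Main results}\label{sec:main}

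We return to integral Chow groups. To pass from $p=0$ to all $p$, we use the following result of Alexandrou and Zhou.

\begin{theorem}[{\cite[Theorem 6.2]{AZ}}]\label{thm:AZ}
Let $k_1\subset k_2$ be algebraically closed fields of characteristic zero. Let $E'$ be an elliptic curve over $k_2$ with $j(E')\notin k_1$, and let $0\neq\alpha\in\CH^1(E',1;\Z/\ell)=E'[\ell]$. For every smooth projective variety $Y$ over $k_1$ and all $c,p\geq0$, the map
$$\alpha\times-:\CH^c(Y,p;\Z/\ell)\to\CH^{c+1}(E'\times Y_{k_2},p+1;\Z/\ell)$$
is injective.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For squarefree $n$ we have $\tor_n=\bigoplus_{\ell\mid n}\tor_\ell$. So it suffices to show that $\tor_\ell(\CH^{p+4}(X_{p+6},p))$ is infinite for each prime $\ell\equiv5\pmod6$.

Let $K_p\subset\C$ be the algebraic closure of $\Q(j(E_1),\ldots,j(E_{p+2}))$. Higher Chow groups with coefficients in $\Z/\ell$ are invariant under extensions of algebraically closed fields; see \cite{Jannsen}. We may therefore regard $X_{p+6}$ as a variety over $K_p$. We argue by induction on $p$.

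Let $p=0$. Since $j(C)$ is transcendental over $k$, there is an isomorphism $K\cong K_0$ which sends $j$ to $j(E_1)$ and $j(C)$ to $j(E_2)$. It identifies $E_0^3\times E^2\times C$ with $X_6$. Note that the equation of $C$ and this isomorphism depend on $\ell$, while $X_6$ does not.

Put $N:=\eps(\CH^4(W\times E^2\times C)\otimes\Z_\ell)$. By \eqref{eq:alg} and Propositions \ref{prop:torsion} and \ref{prop:distinct}, the group $\tor_\ell(N)$ is infinite. By Lemma \ref{lem:motive}, $N\otimes_{\Z_\ell}\Lambda$ is a direct summand of $\CH^4(X_6)\otimes\Lambda$. As $\Lambda$ is free of rank two over $\Z_\ell$, it follows that $\tor_\ell(\CH^4(X_6))$ is infinite.

For the induction step, note that $\tor_\ell(\CH^c(Y,p))$ is the image of the Bockstein map
$$\beta:\CH^c(Y,p+1;\Z/\ell)\to\CH^c(Y,p;\Z/\ell).$$
Choose $0\neq\alpha\in\CH^1(E_{p+3},1;\Z/\ell)$. Then $\beta(\alpha)=0$, because $\Pic^0(E_{p+3})$ is divisible. As $\beta$ is a derivation, we get $\alpha\times\beta(x)=\pm\beta(\alpha\times x)$. Theorem \ref{thm:AZ} for $K_p\subset K_{p+1}$ thus gives an injection
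$$\tor_\ell(\CH^{p+4}(X_{p+6},p))\hookrightarrow\tor_\ell(\CH^{p+5}(X_{p+7},p+1)).\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We may assume that $n=\ell$ is prime. The variety $X_d$ is the product of $X_{p+6}$ with $d-p-6$ elliptic curves. The integral motive of the product of these curves has $\LL^i$ as a direct summand for $0\leq i\leq d-p-6$. So $\CH^{p+4}(X_{p+6},p)$ is a direct summand of $\CH^c(X_d,p)$ for $p+4\leq c\leq d-2$.

By Theorem \ref{thm:main}, there is a subgroup $N\cong\bigoplus_{\mathbb N}\Z/\ell$ of $\CH^c(X_d,p)$ which injects into $\CH^c(X_d,p)/\ell$. An $\F_\ell$-linear retraction $\CH^c(X_d,p)/\ell\to N$ shows that $N$ is a direct summand.

For $p=0$, the elements of $N$ are homologically trivial, because $H^*(X_d,\Z)$ is torsion-free. The retraction kills algebraically trivial cycles, because they are divisible. Hence $N$ is also a direct summand of $\Griff^c(X_d)$.
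\end{proof}

\end{document}
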